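\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bD}{\mathbb D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bq}{\mathbf q}
\newcommand{\be}{\mathbf e}
\newcommand{\sA}{\mathsf A}
\newcommand{\sS}{\mathsf S}
\newcommand{\sL}{\mathsf L}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
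\DeclareMathOperator{\pr}{pr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\title[Kudla's conjecture in arbitrary signature]{The cohomological Kudla conjecture for unitary Shimura varieties of arbitrary signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the cohomological form of Kudla's conjecture on toroidal compactifications for unitary Shimura varieties of every signature $(p,q)$ over an imaginary quadratic field, and in every codimension. The closures of the special cycles form a Hermitian quasi-modular form, whose completion is given by a closed formula in algebraic cycles on the boundary strata. The same formula holds in Chow groups as soon as the series on the open varieties are modular there, hence for $q=1$. For $q=1$ we also settle a conjecture of Greer and Tayou: their boundary correction is valid in Chow groups when the codimension is at most half the dimension, and it fails beyond that range.
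\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By a theorem of Kudla and Millson \cite{KM}, the cohomology classes of the special cycles on a unitary Shimura variety of any signature are the Fourier coefficients of a holomorphic Hermitian modular form. Over an imaginary quadratic field these varieties are almost never compact, and the closures of the cycles in a toroidal compactification need not satisfy the linear relations imposed by modularity. Kudla \cite[Problem 3]{Ku04} asked for boundary terms that restore these relations. For unitary groups of arbitrary signature the expected statement is formulated in \cite[\S2.2]{GT26}, following \cite{BRZ}.

\begin{conjecture}\label{conj}
On a smooth toroidal compactification of a unitary Shimura variety of signature $(p,q)$, the closures of the special cycles of codimension $gq$ can be modified by algebraic cycles supported in the boundary so that their generating series is a holomorphic Hermitian modular form of genus $g$ and weight $p+q$, with values in the Chow group.
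\end{conjecture}

Greer and Tayou \cite{GT} proved this in cohomology for $q=1$ and $2g\le p-1$. Their boundary is a disjoint union of abelian varieties. For $q\ge2$ the boundary is a normal crossings divisor that depends on a fan, and its strata are torus bundles over families of abelian varieties. In this paper we prove the cohomological statement for all $p$, $q$ and $g$.

\subsection{Main results}

Let $k\subset\C$ be an imaginary quadratic field and $(V,h)$ a Hermitian space over $k$ of signature $(p,q)$, with $p,q\geq1$. Put $m=p+q$. Let $L\subset V$ be an $\cO_k$-lattice on which $h(x,x)\in\Z$, and let $\Gamma$ be a neat congruence subgroup of $\mathrm U(L)$ acting trivially on $L^\vee/L$. We write $X$ for the associated connected Shimura variety, of dimension $pq$, and $X^\Sigma$ for any smooth projective toroidal compactification with simple normal crossings boundary.

For $g\ge1$, $T\in\Herm_g(k)_{\ge0}$ and $\mu\in(L^\vee/L)^g$, let $\overline Z(T,\mu)\in\CH^{gq}(X^\Sigma)$ be the closure of the special cycle, multiplied as usual by a power of a top Chern class when $T$ is singular. Set
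\[
\overline\Phi_L=\sum_{T,\mu}\overline Z(T,\mu)\,\bq^T\fe_\mu,\qquad \bq^T=e^{2\pi i\tr(T\tau)} .
\]
In this introduction, \emph{modular} means of weight $m$ for $\mathrm U(g,g)(\Z)$ and the Weil representation $\rho_L$.

\begin{theorem}\label{t:existence}
For all $p,q,g\ge1$ there are classes $\widetilde Z(T,\mu)\in H^{2gq}(X^\Sigma,\Q)$, each differing from $\overline Z(T,\mu)$ by the class of an algebraic cycle supported in $X^\Sigma\setminus X$, such that $\sum\widetilde Z(T,\mu)\bq^T\fe_\mu$ is a holomorphic modular form.
\end{theorem}

This is not a formal consequence of \cite{KM}, since an algebraic class that vanishes on $X$ is not known to come from an algebraic cycle on the boundary. We deduce it from an explicit formula.

A cone $\sigma$ of the fan, with generators $N_1,\dots,N_s$, determines an isotropic subspace $J\subset V$ and a closed stratum $\iota_\sigma:B_\sigma\hookrightarrow X^\Sigma$. This stratum is cut out by $s$ boundary divisors, with classes $b_1,\dots,b_s$. Let $E_J=J_\R/(L\cap J)$. To each cycle $\xi$ on the abelian variety $E_J^g$ we attach a special cycle $Z_\sigma(T,\mu;\xi)$ on $B_\sigma$. Each $N_i$, together with a $g\times g$ matrix $R$, defines a $1$-cycle $\nu(N_i,R)$ on $E_J^g$ that is linear in $R$. These objects are constructed in \S\ref{s:shimura}. Writing $*$ for the Pontryagin product, we put
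\begin{equation}\label{e:main}
\widehat Z(T,\mu;R)=\sum_{\sigma\in\Gamma\backslash\Sigma}\ \sum_{a_1,\dots,a_s\ge1}
\iota_{\sigma*}\Big(\prod_{i=1}^s\frac{b_i^{a_i-1}}{a_i!}\cdot
Z_\sigma\big(T,\mu;\ \nu(N_1,R)^{*a_1}*\dots*\nu(N_s,R)^{*a_s}\big)\Big).
\end{equation}
The zero cone contributes $\overline Z(T,\mu)$. The other terms are supported in the boundary and are polynomials in $R$ without constant term.

\begin{theorem}\label{t:completion}
Let $Y=(\tau-\tau^*)/2i$. For all $p,q,g\ge1$, the series
\[
\widehat\Phi_L=\sum_{T,\mu}\widehat Z\big(T,\mu;(4\pi Y)^{-1}\big)\,\bq^T\fe_\mu
\]
converges in $H^{2gq}(X^\Sigma,\C)$ and transforms like a modular form. In particular $\overline\Phi_L$ is a Hermitian quasi-modular form.
\end{theorem}

The corrections in Theorem \ref{t:existence} can also be written down when $g$ is not too large. Under $\GL_g\times\GL_g$, the polynomials in $R$ decompose into irreducible pieces indexed by partitions $\varkappa$. Let $\widehat Z_\varkappa$ be the corresponding component of $\widehat Z$. Let $r_0\le\min(p,q)$ be the Witt index of $V$.

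\begin{theorem}\label{t:explicit}
If $2g\le m-r_0$, and in particular if $gq\le\frac12\dim X$, then in Theorem \ref{t:existence} one may take
\[
\widetilde Z(T,\mu)=\sum_{\varkappa}\frac{\widehat Z_\varkappa(T,\mu;T)}{\prod_{(i,j)\in\varkappa}(m-2g+i-j)},
\]
where $\varkappa$ runs over the partitions with at most $g$ rows and $r_0$ columns.
\end{theorem}

The proofs are algebraic, and their only global input is modularity on the open varieties. They therefore apply to Chow groups.

\begin{theorem}\label{t:chow}
Fix $k$, $q$ and $g$. Suppose that the generating series of special cycles on $X$ is modular in $\CH^{gq}(X)_\C$ for all lattices of signature $(p,q)$ with $p$ large. Then Theorems \ref{t:existence}, \ref{t:completion} and \ref{t:explicit} hold in $\CH^{gq}(X^\Sigma)_\C$ for every $p$. By Raum's theorem \cite{Raum}, they hold in Chow groups when $q=1$.
\end{theorem}

Now let $(p,q)=(n+1,1)$. Write $\iota:B\hookrightarrow X^\Sigma$ for the boundary and $D$ for its conormal class, which is ample. The correction of \cite[Theorem 1.4]{GT} has the following description. Write $\overline Z(T,\mu)|_B=z_{\rm prim}+D\cdot y$ according to the Lefschetz decomposition, and add $\iota_*y$. Greer and Tayou conjecture that this correction, and also quasi-modularity, remain valid in the Chow groups of all codimensions \cite[Conjecture 1.7]{GT}. Theorem \ref{t:chow} gives the quasi-modularity. For the correction there is a sharp threshold.

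\begin{theorem}\label{t:ball}
Let $(p,q)=(n+1,1)$ and assume that $X$ is not compact.
\begin{enumerate}
\item If $2g\le n+1$, the correction of Greer and Tayou yields a holomorphic modular form with values in $\CH^g(X^\Sigma)_\C$.
\item If $n+2\le 2g\le 2n+2$, it fails even in cohomology, once $L$ is replaced by $aL$ for a large integer $a$. More precisely, there is then no linear map $\psi:H^{2g}(B,\C)\to H^{2g}(X^\Sigma,\C)$ for which $\overline\Phi_L+\psi(\overline\Phi_L|_B)$ is modular. For $g=n+1$ this holds for every $L$.
\end{enumerate}
\end{theorem}

We do not prove Conjecture \ref{conj} in Chow groups for $q\ge2$. The hypothesis of Theorem \ref{t:chow} is an open problem in that case. For $2g>m-r_0$ the completion \eqref{e:main} is still canonical, but our holomorphic correction depends on a choice.

\subsection{Previous and related work}

The closest work is \cite{GT}. For $q=1$, the case of divisors follows from \cite{BHKRY}, and zero-cycles are studied in \cite{BRZ}. Divisors on orthogonal Shimura varieties are treated in \cite{BZ,EGT}. Howard \cite{How} develops the theory of weighted Hermitian theta series. He notes that the boundary series of \cite{GT} lifts to Chow groups, and he announces a forthcoming paper on toroidal compactifications in signature $(n,1)$. We know of no earlier result on Conjecture \ref{conj} for $q\geq 2$. Chow-valued modularity on the open varieties with $q=1$ is due to Raum \cite{Raum}, building on \cite{Liu,Xia}. We use his preprint only for the last sentence of Theorem \ref{t:chow} and for Theorem \ref{t:ball}(1).

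Several ideas below are borrowed. Separating the interior from the boundary by a splitting lemma is the method of \cite{Greer,EGT,GT}, and our induction over strata follows the Euler class argument of Atiyah and Bott \cite{AB}. Enlarging $V$ by a definite space is the embedding trick of \cite{YZZ,Ku21}. The appearance of special cycles with coefficients at the boundary goes back to Funke and Millson \cite{FM}. Formula \eqref{e:main} is modelled on piecewise polynomial classes, as in \cite{MPS}. Theorem \ref{t:explicit} uses holomorphic projection in the sense of Sturm and Shimura \cite{Sturm,Shimura}.

\subsection{Strategy of proof}

\begin{itemize}
\item We show that \eqref{e:main} is compatible with refining the fan and with replacing $L$ by $L\oplus\Lambda$, where $\Lambda$ is positive definite. Restriction from $L\oplus\Lambda$ to $L$ multiplies the series by the theta series of $\Lambda$, and this factor can be removed.
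\item Adding $\Lambda$ adds a constant abelian variety to each boundary stratum. On it we construct an explicit cycle, depending polynomially on a parameter, that is an approximate eigenvector for the Chern classes of the boundary divisors. This is the main new tool.
\item The resulting correspondence has two uses. It gives a splitting lemma in every degree: up to a kernel that dies on restriction to $L$, a class for $L\oplus\Lambda$ is determined by its restrictions to the open strata. It also carries modularity from the interior of a larger Shimura variety to each open stratum of a given one.
\end{itemize}

\subsection{Organization of the paper}

Section \ref{s:forms} contains what we need about modular forms. Section \ref{s:shimura} constructs the cycles in \eqref{e:main} and proves their functoriality. Section \ref{s:boundary} contains the splitting lemma and the modularity on the strata. The main theorems are proved in Section \ref{s:proofs}.

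\section{Hermitian quasi-modular forms}\label{s:forms}

\subsection{Hermitian modular forms}

We write $\be(t)=e^{2\pi it}$. Hermitian forms are linear in the first variable, and $y^\dagger x=h(x,y)$. The space $V_\R=V\otimes_\Q\R$ is a complex vector space. An element $x\in V_\R^g$ is a row of vectors, with Gram matrix $h(x)=x^\dagger x$. All lattices satisfy $h(x,x)\in\Z$, and $L^\vee$ is the dual for $\mathrm{Tr}_{k/\Q}h$.

The group $\mathrm U(g,g)(\Z)$ acts on $\cH_g=\{\tau\in \mathrm M_g(\C):Y>0\}$. It is generated by the elements
\[
\mathsf m(U):\tau\mapsto U\tau U^*,\qquad \mathsf n(Q):\tau\mapsto\tau+Q,\qquad \sS:\tau\mapsto-\tau^{-1},
\]
with $U\in\GL_g(\cO_k)$ and $Q\in\Herm_g(\cO_k)$; see \cite[\S2.1]{GT}. The Weil representation on $\C[(L^\vee/L)^g]$ is given by
\begin{gather*}
\rho_L(\mathsf m(U))\fe_\mu=\det(U)^{-m}\fe_{\mu U^{-1}},\qquad
\rho_L(\mathsf n(Q))\fe_\mu=\be(\tr h(\mu)Q)\fe_\mu,\\
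\rho_L(\sS)\fe_\mu=\frac{i^{-g(p-q)}}{|L^\vee/L|^{g/2}}\sum_{\mu'}\be\Big(-\sum_j\mathrm{Tr}_{k/\Q}h(\mu_j,\mu_j')\Big)\fe_{\mu'} .
\end{gather*}
Thus $\rho_{L\oplus\Lambda}=\rho_L\otimes\rho_\Lambda$. Put $R(\tau)=(4\pi Y)^{-1}$. For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\mathrm U(g,g)(\R)$ we have
\begin{equation}\label{e:R}
R(\gamma\tau)=(c\tau+d)R(\tau)(\tau c^*+d^*)+\tfrac1{2\pi i}(c\tau+d)c^* .
\end{equation}

\begin{definition}
Let $\mathcal A$ be a complex vector space. Let $F=\sum_Tc(T;R)\bq^T$ be a formal series, indexed by the semi-positive elements of a lattice in $\Herm_g(k)$. Assume that the $c(T;R)$ are polynomials of bounded degree in a matrix $R$, with coefficients in $\mathcal A\otimes\C[(L^\vee/L)^g]$.

We call $F$ \emph{convergent} if, after applying any linear form on $\mathcal A$, the coefficient of each monomial in $R$ converges absolutely on $\cH_g$. We call it \emph{modular} of weight $m$ and type $\rho_L$ if moreover, with $R=R(\tau)$, the resulting functions satisfy
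\[F(\gamma\tau)=\det(c\tau+d)^m\rho_L(\gamma)F(\tau)\qquad(\gamma\in \mathrm U(g,g)(\Z)).\]
The series $F|_{R=0}$ is then called \emph{quasi-modular}.
\end{definition}

A modular series that does not involve $R$ is a holomorphic modular form. The image of a modular series under a linear map is modular.

\begin{lemma}\label{l:unique}
If $F$ is modular and $F|_{R=0}=0$, then $F=0$.
\end{lemma}

\begin{proof}
The entries of $R(\tau)$ are algebraically independent over the holomorphic functions. So the transformation laws are identities of polynomials in $R$. The law for $\sS$ and \eqref{e:R} show that $F(\tau,R)$ vanishes at $R=-(2\pi i\tau)^{-1}$. By the law for $\mathsf n(Q)$, it vanishes at $R=-(2\pi i(\tau+Q))^{-1}$ for all $Q\in\Herm_g(\cO_k)$. These matrices are Zariski dense.
\end{proof}

\subsection{Theta series}

Let $\Lambda$ be a positive definite lattice of rank $n$. Let $\omega$ be a polynomial map from $\Lambda_\R^g$ to a finite-dimensional space, regarded as a polynomial in $\lambda$ and $\lambda^\dagger$. In orthonormal coordinates put $\Delta_R=\sum_{l,i,j}R_{ji}\,\partial^2/\partial\lambda_{li}\partial\bar\lambda_{lj}$, and define
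\[
\theta_{\Lambda,\omega}=\sum_{\lambda\in(\Lambda^\vee)^g}\omega(\lambda)\bq^{h(\lambda)}\fe_\lambda,\qquad
\widehat\theta_{\Lambda,\omega}=\sum_{\lambda\in(\Lambda^\vee)^g}(e^{-\Delta_R}\omega)(\lambda)\bq^{h(\lambda)}\fe_\lambda .
\]
We write $\theta_\Lambda$ when $\omega=1$. This is a holomorphic modular form of weight $n$ and type $\rho_\Lambda$. The next lemma is a vector-valued form of a known transformation law; compare \cite{Roehrig,How}.

\begin{lemma}\label{l:theta}
Let $\omega^\tau(\lambda,\lambda^\dagger)=\omega(\lambda\tau,\tau\lambda^\dagger)$. Then
$\widehat\theta_{\Lambda,\omega}(-\tau^{-1})=\det(\tau)^n\rho_\Lambda(\sS)\,\widehat\theta_{\Lambda,\omega^\tau}(\tau)$.
\end{lemma}

\begin{proof}
Put $f_{\tau,\omega}=(e^{-\Delta_{R(\tau)}}\omega)\bq^{h(\lambda)}$. By Poisson summation, it is enough to show that the Fourier transform of $f_{-\tau^{-1},\omega}$ is $\det(\tau/i)^nf_{\tau,\omega^\tau}$. We may check this on the generating function $\omega=\be(\tr(\alpha^\dagger\lambda+\lambda^\dagger\beta))$, on which $e^{-\Delta_R}$ acts by $\exp(4\pi^2\tr\beta R\alpha^\dagger)$. The Gaussian integral gives
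\[
\det(\tau/i)^n\exp\big(4\pi^2\tr\beta R(-\tau^{-1})\alpha^\dagger\big)\,\be\big(\tr(\beta+\lambda)\tau(\alpha+\lambda)^\dagger\big).
\]
Since $R(-\tau^{-1})=\tau R(\tau)\tau+\tau/2\pi i$, this equals $\det(\tau/i)^nf_{\tau,\omega^\tau}$.
\end{proof}

\begin{lemma}\label{l:division}
Fix a positive definite lattice $\Lambda_0$ and a polynomial map $\omega$ whose values span a space $\cW$.
\begin{enumerate}
\item For each $\tau$, the components of $\widehat\theta_{a\Lambda_0,\omega}(\tau)$ span $\cW$ when the integer $a$ is large.
\item Let $F$ be a formal series with coefficients in $\cW^\vee$. If $F(\theta_{a\Lambda_0,\omega})$ is convergent for all $a$, then $F$ is convergent.
\end{enumerate}
\end{lemma}

\begin{proof}
The span of the values of a polynomial map is the span of its coefficients. So the values of $e^{-\Delta_R}\omega$ on $\Lambda_0^g$ also span $\cW$. As $a\to\infty$, the component indexed by $\lambda\in\Lambda_0^g$ tends to $(e^{-\Delta_R}\omega)(\lambda)\bq^{h(\lambda)}$. This proves (1).

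For (2), fix $Y>0$ and choose $\lambda_j\in\Lambda_0^g$ such that the $\omega(\lambda_j)$ form a basis of $\cW$. In this basis, the series
\[
\bq^{-h(\lambda_j)}\sum_{\lambda\in\lambda_j+a\Lambda_0^g}\omega(\lambda)\bq^{h(\lambda)}
\]
are the columns of a matrix $1+\epsilon$. For large $a$, only exponents with $\tr TY\ge1$ occur in $\epsilon$, and $\epsilon$ has norm less than $1$ for the norm $\sum\|c(T)\|e^{-2\pi\tr TY}$. Hence $\sum(-\epsilon)^j$ converges both in this norm and formally, for the filtration by $\tr TY$. By hypothesis $F(1+\epsilon)$ has finite norm. Therefore so does $F$.
\end{proof}

\subsection{Holomorphic projection}

We have $\C[R]=\bigoplus_\varkappa\cP_\varkappa$, summed over partitions with at most $g$ rows. Here $\cP_\varkappa$ is the irreducible $\GL_g\times\GL_g$-module generated by $\prod_i\det_i^{\varkappa_i-\varkappa_{i+1}}$, where $\det_i$ is the $i$th leading principal minor. The largest degree in $R_{11}$ of an element of $\cP_\varkappa$ is $\varkappa_1$. Hence $\cP^{\le r}=\bigoplus_{\varkappa_1\le r}\cP_\varkappa$ consists of the polynomials that have degree at most $r$ on every line whose direction has rank one. In particular it is stable under the substitutions \eqref{e:R}.

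Put $c_\varkappa(s)=\prod_{(i,j)\in\varkappa}(s-2g+i-j)$. Define a differential operator $\Pi_s:\cO(\cH_g)\otimes\cP^{\le r}\to\cO(\cH_g)$ by
\[
\Pi_s\big(\varphi(R)\bq^T\big)=c_\varkappa(s)^{-1}\varphi(T)\bq^T\qquad(\varphi\in\cP_\varkappa).
\]
Its coefficients are rational in $s$ and have no pole for $s\ge 2g+r$.

\begin{proposition}\label{p:projection}
If $m\ge2g+r$, then $\Pi_m$ commutes with the weight $m$ action of $\mathrm U(g,g)(\R)$.
\end{proposition}

\begin{proof}
The group is connected, so we may work with an element $\mathsf X$ of its Lie algebra, acting in weight $s$. By \eqref{e:R}, the commutator $[\Pi_s,\mathsf X]$ is a differential operator whose coefficients are polynomial in $\tau$ and rational in $s$. It is therefore enough to show that it vanishes for all large integers $s$.

Let $\cO_0$ be the space of functions $\int\phi(T)\bq^TdT$, with $\phi$ smooth and compactly supported in the positive cone. It is stable under differentiation and under multiplication by polynomials in $\tau$. For large $s$, the space $\cO_0\otimes\cP^{\le r}$ is square integrable for $\det(Y)^{s-2g}$ times Lebesgue measure. The group acts unitarily for this measure, so $\mathsf X$ is skew-symmetric on $\cO_0\otimes\cP^{\le r}$. Gindikin's gamma integral \cite[\S VII.1]{FK} gives, for $\varphi\in\cP_\varkappa$ and $T>0$,
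\[
\int_{Y>0}\varphi\big((4\pi Y)^{-1}\big)e^{-4\pi\tr TY}\det(Y)^{s-2g}dY=\frac{\varphi(T)}{c_\varkappa(s)}\int_{Y>0}e^{-4\pi\tr TY}\det(Y)^{s-2g}dY .
\]
By Plancherel's formula in the real part of $\tau$, the operator $\Pi_s$ is thus the orthogonal projection of $\cO_0\otimes\cP^{\le r}$ onto $\cO_0$. Since $\mathsf X$ is skew-symmetric and preserves $\cO_0$, it commutes with this projection. Finally, a differential operator that kills $\cO_0\otimes\cP^{\le r}$ kills $\varphi(R)\bq^T$ for all $T>0$, and so it is zero.
\end{proof}

\section{Unitary Shimura varieties and toroidal compactifications}\label{s:shimura}

\subsection{Special cycles and modularity}

Let $\bD$ be the set of positive definite complex $p$-planes $P\subset V_\R$, open in the Grassmannian, and let $X=\Gamma\backslash\bD$. Using negative planes instead gives the complex conjugate variety, which does not affect any of our statements. Let $\cF$ be the rank $q$ bundle with fibre $V_\R/P$. The $\Gamma$-orbits of pairs $(P,x)$ with $x\in(\mu+L^g)\cap P^g$ and $h(x)=T$ form a variety that is finite over $X$. Its direct image, multiplied by $c_q(\cF)^{g-\rk T}$, is the special cycle $Z(T,\mu)\in\CH^{gq}(X)$. Put $\Phi_L=\sum Z(T,\mu)\bq^T\fe_\mu$.

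\begin{theorem}\label{t:input}
The series $\Phi_L$ is modular of weight $m$ and type $\rho_L$:
\begin{enumerate}
\item with values in $H^{2gq}(X,\C)$, for all $(p,q)$ and $g\le p$ \textup{(Kudla--Millson \cite{KM})};
\item with values in $\CH^g(X)_\C$, when $q=1$ \textup{(Raum \cite[Theorem A]{Raum})}.
\end{enumerate}
\end{theorem}

We treat cohomology and Chow groups together. For a smooth quasi-projective variety $S$, let $\sA^j(S)$ denote either $\CH^j(S)_\C$ or the lowest weight part $W_{2j}H^{2j}(S,\C)$. Both theories have products, pullbacks, proper pushforwards and cycle classes, with the usual compatibilities. Both are invariant under pullback to a vector bundle. For a smooth closed subvariety $S'\subset S$ of codimension $s$, the sequence
\begin{equation}\label{e:loc}
\sA^{j-s}(S')\to\sA^j(S)\to\sA^j(S\setminus S')\to0
\end{equation}
is exact. In cohomology this follows from the Gysin sequence and the strictness of the weight filtration \cite{Deligne}. We shall prove our results under the following hypothesis, for fixed $k$, $q$ and $g$.
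\begin{equation}\tag{M}\label{M}
\text{$\Phi_L$ is modular with values in $\sA^{gq}(X)$ whenever $p$ is large enough.}
\end{equation}

\subsection{Toroidal compactification}

Let $J\subset V$ be a totally isotropic subspace, possibly zero. Let $\fu_J$ be the space of skew-Hermitian endomorphisms of $V$ with image in $J$. Its complexification $\fu_{J,\C}=\Hom_\C(V_\R/J_\R^\perp,J_\R)$ is spanned by the operators $ee'^\dagger$ with $e,e'\in J_\R$. It contains the lattice $\fu_{J,\Z}=\{N\in\fu_J:1+N\in\Gamma\}$. It also contains the cone $\fu_J^+$ of real $N$ for which $h(iNx,x)$ is positive definite on $V_\R/J_\R^\perp$. The domain $\bD(J)=\exp(\fu_{J,\C})\bD$ consists of the $p$-planes $P$ that are transverse to $J_\R^\perp$ and for which $P\cap J_\R^\perp$ is positive definite.

Let $\Sigma$ be a $\Gamma$-admissible fan supported on $\bigcup_J\fu_J^+$. We call $(\Gamma,\Sigma)$ a \emph{good pair} if $\Sigma$ is smooth and projective and no two rays of one cone are $\Gamma$-equivalent. Every admissible fan has a good refinement. The interior of a cone $\sigma$ lies in $\fu_J^+$ for a unique $J=J_\sigma$. By neatness, the stabilizer of $\sigma$ is the group $\Gamma_J$ of elements acting trivially on $J$. We call $\sigma$ \emph{full} if it spans $\fu_{J,\R}$; the zero cone is full. Every cone is a face of a full cone with the same $J$.

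We use the following standard facts about good pairs \cite{AMRT,Harris,Pink}.

\smallskip\noindent
(T1) Put $\bD_\sigma=\exp(\C\sigma)\backslash\bD(J_\sigma)$. Then $X^\Sigma=\Gamma\backslash\coprod_\sigma\bD_\sigma$. Let $N_1,\dots,N_s$ be the primitive generators of $\sigma$. In a chart around a point of $\bD_\sigma$, the point $\exp(\sum t_iN_i)P$, with $P$ in a local slice, has coordinates $(\be(t_1),\dots,\be(t_s),P)$. The boundary is where some $\be(t_i)$ vanishes. The open and closed strata are $B_\sigma^\circ=\Gamma_{J_\sigma}\backslash\bD_\sigma$ and $B_\sigma=\Gamma_{J_\sigma}\backslash\coprod_{\eta\ge\sigma}\bD_\eta$.

\smallskip\noindent
(T2) The quotient $\Gamma_J\backslash\bD(J)$ is an algebraic torsor under the torus $\fu_{J,\C}/\fu_{J,\Z}$ over a smooth quasi-projective variety $C=C_J$. Let $\Theta\in\CH^1(C)\otimes\fu_{J,\Z}$ be its Chern class. Put $r=\dim J$. If $\eta$ is a full cone with $J_\eta=J$ and generators $N_1,\dots,N_{r^2}$, then $B_\eta^\circ=C$ and $\Theta=\sum b_iN_i$.

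Let $\sigma=\langle N_1,\dots,N_s\rangle$ be a face with $J_\sigma=J$. The strata between $\sigma$ and $\eta$ form the sum of the line bundles on $C$ with classes $b_i$, $i>s$, and $B_\sigma^\circ$ is the complement of the coordinate hyperplanes. By \eqref{e:loc} and homotopy invariance,
\begin{equation}\label{e:stratum}
\sA(B_\sigma^\circ)=\sA(C)/(b_{s+1},\dots,b_{r^2}).
\end{equation}
Under this identification, the restriction to $B_\sigma^\circ$ of a class on $X^\Sigma$ is the image of its restriction to $C$.

\smallskip\noindent
(T3) For $z\in\bD_\eta$ represented by $P$, the space $P_z=P\cap J_{\eta,\R}^\perp$ is well defined. On a chart around $z$, the map $z'\mapsto P_{z'}\cap J_{\eta,\R}^\perp$ to the Grassmannian of $J_{\eta,\R}^\perp$ is holomorphic, and it is a submersion on every stratum. Pulling back the universal quotient gives the canonical extension of $\cF$, with fibre $\cF_z=J^\perp_{\eta,\R}/P_z$. On $B_\sigma$ it contains the constant subbundle $J_{\sigma,\R}$. We put $\cF_\sigma=\cF/J_{\sigma,\R}$.

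\smallskip\noindent
(T4) Let $L'=L\oplus\Lambda$ with $\Lambda$ positive definite, possibly zero. Let $(\Gamma',\Sigma')$ be a good pair for $L'$. Suppose that $\Gamma\subset\Gamma'$ and that each cone of $\Sigma$ lies in a cone of $\Sigma'$. Then $P\mapsto P\oplus\Lambda_\R$ extends to a morphism $f:X^\Sigma\to X'^{\Sigma'}$, which we call a \emph{morphism of good pairs}. It satisfies $f^*\cF'=\cF$.

If $\sigma'$ is the smallest cone containing $\sigma$, then $J_{\sigma'}=J_\sigma$ and $f(B_\sigma^\circ)\subset B'^\circ_{\sigma'}$. The generator of a ray of $\sigma$ is $\sum m_iN_i'$, where the $N_i'$ generate $\sigma'$ and $m_i$ is the multiplicity of the corresponding divisor in $f^*B_i'$. Given any good pairs for $L$ and for $L'$, some good pair for $L$ maps to both.

\subsection{Special cycles in the boundary}

Fix a cone $\sigma$ and put $J=J_\sigma$ and $E_J=J_\R/(L\cap J)$. Let $\cZ_\sigma(T,\mu)$ be the set of $\Gamma_J$-orbits of pairs $(z,x)$, where
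\[
z\in\coprod_{\eta\ge\sigma}\bD_\eta,\qquad x\in(\mu+L^g)/(L\cap J)^g,\qquad x\in(P_z\oplus J_\R)^g,\qquad h(x)=T .
\]
Taking $z$, or the $J_\R$-component of $x$, gives maps
\[
B_\sigma\xleftarrow{\ \pi\ }\cZ_\sigma(T,\mu)\xrightarrow{\ u\ }E_J^g .
\]
The set is empty unless $T\ge0$. The following lemma is an elementary instance of the finiteness principle of \cite{CDK}.

\begin{lemma}\label{l:finite}
The set $\cZ_\sigma(T,\mu)$ is a smooth projective variety, and $u$ is a morphism. The map $\pi$ is a finite immersion, transverse to all strata of $B_\sigma$, with normal bundle $\cF_\sigma^{\oplus\rk T}$.
\end{lemma}

\begin{proof}
Let $z\in\bD_\eta$ with $\eta\ge\sigma$. We claim that, over a small chart around $z$, only finitely many $x$ occur, and that all of them lie in $(J_\eta^\perp)^g$.

For $P\in\bD(J_\eta)$ and $\bar x\in V_\R/J_{\eta,\R}^\perp$, let $y_P(\bar x)$ be the minimum of $h(v,v)$ over the lifts $v\in P$ of $\bar x$. This is a Hermitian form that depends continuously on $P$. For real $N\in\fu_{J_\eta,\R}$ we have
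\[
y_{\exp(tN)P}(\bar x)=y_P(\bar x)+2\operatorname{Im}(t)\,h(iN\bar x,\bar x).
\]
The sum of the generators of $\eta$ lies in $\fu^+_{J_\eta}$. So, by (T1), we may shrink the chart until $y_P>\max_iT_{ii}$ on all nonzero vectors in the image of $L^\vee$, for every interior point $P$ of the chart.

Let $(z',x)$ be a pair with $z'$ in the chart. The orbit $z'$ contains an interior point $P$ of the chart, and $P_{z'}\subset P$. Write $x_i=v_i+j_i$ with $v_i\in P_{z'}$ and $j_i\in J_\R$. Then $y_P(\bar x_i)\le h(v_i,v_i)=T_{ii}$, so $\bar x_i=0$. Thus $v_i$ is a vector of norm $T_{ii}$ in $P\cap J_{\eta,\R}^\perp$. This space moves in a compact family of positive definite subspaces. Hence $v_i$ is bounded, and the claim follows.

Each such $x$ defines a holomorphic section of $\cF^g$ on the chart. Over the chart, $\cZ_\sigma(T,\mu)$ is the disjoint union of the zero loci of the induced sections of $\cF_\sigma^g$ on $B_\sigma$. Such a locus is the preimage of a sub-Grassmannian under $z'\mapsto (P_{z'}\cap J_{\eta,\R}^\perp+J_\R)/J_\R$. By (T3), this map is a submersion on every stratum. When the locus is not empty, the linear relations among the $x_i$ modulo $J$ are given by $\ker T$. This proves smoothness and transversality, and it identifies the normal bundle. On the zero locus the section takes values in $J_\R^g$ and induces $u$, so $u$ is holomorphic. Algebraicity follows from GAGA.
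\end{proof}

For $\xi\in\CH(E_J^g)_\C$ we define
\[
Z_\sigma(T,\mu;\xi)=\pi_*\big(c_{\rm top}(\cF_\sigma)^{g-\rk T}\cdot u^*\xi\big)\in\CH(B_\sigma)_\C .
\]
Let $[0]$ denote the class of the origin. For the zero cone, Lemma \ref{l:finite} shows that $Z_0(T,\mu;[0])$ is the closure of the special cycle multiplied by $c_q(\cF)^{g-\rk T}$. This is the class $\overline Z(T,\mu)$.

\begin{lemma}\label{l:functorial}
\begin{enumerate}
\item If $\sigma\le\eta$, then $Z_\sigma(T,\mu;\xi)|_{B_\eta}=Z_\eta(T,\mu;\xi)$. On the right, $\xi$ is pushed forward along $E_{J_\sigma}^g\hookrightarrow E_{J_\eta}^g$.
\item In the situation of \textup{(T4)}, for $\mu'\in(\Lambda^\vee/\Lambda)^g$, we have on $B_\sigma$
\[
f^*Z'_{\sigma'}\big(T,(\mu,\mu');\xi\big)=\sum_{\lambda\in\mu'+\Lambda^g}Z_\sigma\big(T-h(\lambda),\mu;\xi\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
All the fibre products below are smooth, so the excess intersection formula \cite[Theorem 6.3]{Fulton} applies.

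(1) The fibre product $\mathcal Y=\cZ_\sigma\times_{B_\sigma}B_\eta$ is transverse by Lemma \ref{l:finite}. It is also the preimage of $E_{J_\sigma}^g$ in $\cZ_\eta$, because both are locally cut out in $B_\eta$ by the same sections of $\cF_\sigma^g$. If $J_\sigma=J_\eta$, the result follows at once.

Otherwise let $\delta=\dim J_\eta-\dim J_\sigma>0$. The normal bundle of $\mathcal Y$ in $\cZ_\eta$ has class $\rk T\cdot([\cF_\sigma]-[\cF_\eta])$ in $K$-theory, which is trivial of rank $\delta\rk T$. If $\rk T=g$, the preimage is transverse and the result follows. If $\rk T<g$, the excess bundle has positive rank and trivial Chern classes, so the right side vanishes. The left side vanishes too, since $\cF_\sigma$ has a trivial subbundle on $B_\eta$.

(2) We have $P_{f(z)}=P_z\oplus\Lambda_\R$, and the section of $\cF'^g$ defined by $(x,\lambda)$ pulls back to the section defined by $x$. So the fibre product is $\coprod_\lambda\cZ_\sigma(T-h(\lambda),\mu)$, compatibly with $u$. On the piece indexed by $\lambda$, the excess bundle has class $(\rk T-\rk(T-h(\lambda)))[\cF_\sigma]$. This gives the formula.
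\end{proof}

\subsection{The completed cycles}

Let $A$ be an abelian variety isogenous to a power of $\C/\cO_k$, with Lie algebra $\mathfrak a$. Let $\cD(A)\subset\CH(A)_\C$ be the subalgebra generated by the symmetric divisor classes. It surjects onto $\bigoplus_j H^{j,j}(A)$, because divisors span $H^{1,1}(A)$.

O'Sullivan \cite{OS} constructs, for every abelian variety, a subalgebra of the rational Chow ring that contains the symmetric divisors and maps isomorphically onto the Chow ring modulo numerical equivalence. These subalgebras are stable under pullback and pushforward along homomorphisms. It follows that $\cD(A)$ has the same stability and that
\[
\cD(A)\simeq\bigoplus_j\textstyle\bigwedge^j\mathfrak a\otimes\bigwedge^j\bar{\mathfrak a}\ \subset\ H_*(A,\C)=\bigwedge^*(\mathfrak a\oplus\bar{\mathfrak a}).
\]
Under this identification, the Pontryagin product is the exterior product. Intersection with a cohomology class is contraction with the invariant form that represents it.

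For $e\in J_\R$, let $e^{(i)}\in J_\R^g$ be $e$ placed in the $i$th slot. For $N\in\fu_{J,\C}$ and $R\in\mathrm M_g(\C)$, define $\nu(N,R)\in\cD(E_J^g)$, bilinearly in $N$ and $R$, by
\begin{equation}\label{e:nu}
\nu(ee'^\dagger,R)=\sum_{i,j}R_{ji}\;e^{(i)}\wedge\overline{e'^{(j)}} .
\end{equation}
This is compatible with inclusions $J\subset J'$. It satisfies $\nu(N,U^*RU)=U_*\nu(N,R)$, where $U$ acts on $J_\R^g$ on the right.

Let $-d_k$ be the discriminant of $k$. Suppose that $iN=\sqrt{d_k}\,ee^\dagger$ and $R=\mathbf a^*\mathbf a$, with nonzero $e\in J$ and $\mathbf a\in k^g$. Then $\nu(N,R)$ is a positive rational multiple of the elliptic curve tangent to $e\mathbf a$. Hence $\nu(N,R)$ has rational coefficients whenever $N\in\fu_J$ and $R\in\Herm_g(k)$.

All the terms of \eqref{e:main} are now defined, and they have codimension $gq$. We put $\widehat\Phi_L=\sum\widehat Z(T,\mu;R)\bq^T\fe_\mu$.

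\begin{proposition}\label{p:completed}
\begin{enumerate}
\item If $\eta$ is full, then $\widehat Z(T,\mu;R)|_{B_\eta^\circ}=Z_\eta\big(T,\mu;\exp\nu(\Theta,R)\big)$. Here $\exp$ refers to the Pontryagin product, and the components of $\Theta$ act by intersection on $B_\eta^\circ$.
\item For a morphism of good pairs, $f^*\widehat\Phi_{L\oplus\Lambda}=\widehat\Phi_L\otimes\theta_\Lambda$.
\item The series $\widehat\Phi_L$ formally satisfies the transformation laws for $\mathsf m(U)$ and $\mathsf n(Q)$.
\item As a polynomial in $R$, the class $\widehat Z(T,\mu;R)$ lies in $\cP^{\le r_0}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Only the faces $\sigma$ of $\eta$ contribute. For such a face, restricting $\iota_{\sigma*}\alpha$ gives $b_1\cdots b_s\,\alpha$. Now apply Lemma \ref{l:functorial}(1) and expand $\exp\sum b_i\nu(N_i,R)$.

(2) Omitting $T$ and $\mu$, we rewrite \eqref{e:main} as a sum over ordered tuples of boundary divisors, with repetitions allowed:
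\[
\widehat Z=\sum_{j\ge0}\frac1{j!}\sum_{(B_1,\dots,B_j)}\sum_\sigma\iota_{\sigma*}\Big(Z_\sigma\big(\nu(N_1,R)*\dots*\nu(N_j,R)\big)\cdot(B_1\cdots B_j)_\sigma\Big).
\]
Here $B_\sigma$ runs over the components of $B_1\cap\dots\cap B_j$, and $N_i$ generates the ray of $\sigma$ corresponding to $B_i$. The class $(B_1\cdots B_j)_\sigma$ is the part of the refined intersection product that lies on $B_\sigma$.

Use this expression on $X'^{\Sigma'}$. Refined pullback commutes with proper pushforward and with intersection by divisors \cite[Chapters 6 and 8]{Fulton}. So pulling back replaces each $B_i'$ by $f^*B_i'$ and pulls back the coefficient. Expand the $f^*B_i'$, and collect the terms that belong to a given tuple $(B_1,\dots,B_j)$ and component $B_\sigma$. By Lemma \ref{l:functorial}(1), their coefficients can all be computed on $B'_{\sigma'}$. By (T4) and the linearity of $\nu$ in $N$, they add up to $f^*Z'_{\sigma'}(\nu(N_1,R)*\dots*\nu(N_j,R))$. Lemma \ref{l:functorial}(2) finishes the proof.

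(3) The substitution $x\mapsto xU$ gives $\widehat Z(U^*TU,\mu U;U^*RU)=\widehat Z(T,\mu;R)$. This is the law for $\mathsf m(U)$. If $\cZ_\sigma(T,\mu)$ is not empty, then $\tr TQ\equiv\tr h(\mu)Q$ modulo $\Z$. This is the law for $\mathsf n(Q)$.

(4) For a matrix $R'=\mathbf a^*\mathbf a'$ of rank one, each $\nu(N,R')$ lies in $(J_\R\mathbf a')\wedge\overline{(J_\R\mathbf a)}$. A product of more than $\dim J$ such bivectors is zero.
\end{proof}

\begin{example}
Take $L=\cO_k^2$ with $h(x,y)=(x_1\bar y_2-x_2\bar y_1)/i\sqrt{d_k}$. Take $g=1$ and $\Gamma\subset\mathrm{SL}_2(\Z)$, so that $X$ is a modular curve. At a cusp of width $w$ we get $\nu(N,R)=wR\,[E_J]$. The widths add up to $\frac12[\mathrm{SL}_2(\Z):\Gamma]$. Therefore
\[
\deg\widehat\Phi_L=[\mathrm{SL}_2(\Z):\Gamma]\Big(-\frac1{24}+\frac1{8\pi Y}+\sum_{t\ge1}\sigma_1(t)\bq^t\Big),
\]
which is a multiple of the non-holomorphic Eisenstein series of weight $2$.
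\end{example}

\section{Splitting and modularity at the boundary}\label{s:boundary}

\subsection{An auxiliary abelian variety}

Let $f$ be a morphism of good pairs, with $L'=L\oplus\Lambda$. Let $\eta\in\Sigma$ be a full cone, and put $J=J_\eta$ and $r=\dim J$. Then $f$ maps $C=B_\eta^\circ$ to $C'=B'^\circ_{\eta'}$, and $f^*\Theta'=\Theta$.

Extend each $v\in\Hom_k(\Lambda_\Q,J)$ by zero on $V$. Consider the elements of $\Gamma'$ of the form $\exp(N+v^\dagger-v)$ with $N\in\fu_J$. The $v$ that occur form a lattice in $\Hom_\C(\Lambda_\R,J_\R)$. Let $A$ be the quotient by this lattice. It is isogenous to a power of $\C/\cO_k$. Since $\Gamma'$ acts trivially on the discriminant group, each $\lambda\in(\Lambda^\vee)^g$ defines a homomorphism
\[
u_\lambda:A\to E_J^g,\qquad w\mapsto w\lambda .
\]
For any $\lambda\in\Lambda_\R^g$, the same formula defines a map of Lie algebras, and hence a map $u_{\lambda*}:\cD(A)\to\cD(E_J^g)$.

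Choose a basis $(e_c)$ of $J_\R$ and an orthonormal basis of $\Lambda_\R$. Let $w_{cl}$ be the matrix entries of $w$, and put $\Omega_{cd}=\sum_ldw_{cl}\wedge d\bar w_{dl}$.

\begin{lemma}\label{l:product}
The map $(P,w)\mapsto P\oplus(1-w)\Lambda_\R$ induces a morphism $\jmath:C\times A\to C'$ that equals $f$ on $C\times\{0\}$. It has the following properties.
\begin{enumerate}
\item $\jmath^*\Theta'=\Theta+\Theta_A$, where $\Theta_A=-\sum_{c,d}\Omega_{cd}\,e_ce_d^\dagger\in\cD(A)\otimes\fu_{J,\C}$.
\item For $\xi\in\cD(A)$, with $\pr$ the projection to $C$,
\[
\pr_*\big(\jmath^*\overline Z{}'(T,(\mu,\mu'))\cdot\xi\big)=\sum_{\lambda\in\mu'+\Lambda^g}Z_\eta\big(T-h(\lambda),\mu;u_{\lambda*}\xi\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The formula defines a holomorphic map $\bD(J)\times\Hom_\C(\Lambda_\R,J_\R)\to\bD'(J)$. It is equivariant for $\Gamma_J$ and $\exp\fu_{J,\C}$ acting on the first factor. We have
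\[\exp(N+v^\dagger-v)=1+N+v^\dagger-v-\tfrac12vv^\dagger .\]
This element sends $(1-w)\Lambda_\R$ to $(1-w-v)\Lambda_\R$. Modulo the latter space, $v^\dagger y\equiv(w+v)v^\dagger y$ for all $y\in V_\R$. So the element acts by
\begin{equation}\label{e:cocycle}
(P,w)\longmapsto\big(\exp(N+wv^\dagger+\tfrac12vv^\dagger)P,\ w+v\big).
\end{equation}
Thus $\jmath$ is well defined. It is induced by a morphism of mixed Shimura data, so it is algebraic \cite{Pink}.

(1) Let $\chi$ be an integral linear form on $\fu_{J,\Z}$. By \eqref{e:cocycle}, the associated line bundle on $C'$ restricts on every fibre $\{z\}\times A$ to the same Appell--Humbert bundle. Its Hermitian form is $2i\chi(wv^\dagger)$. Its semi-character is $\be(\chi(N))$, which takes values in the roots of unity. So its class in $\CH^1(A)_\Q$ is symmetric, and it is represented by $-\chi(dw\wedge dw^\dagger)=\chi(\Theta_A)$. The seesaw theorem gives (1).

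(2) By Lemma \ref{l:functorial}(1), $\overline Z{}'$ restricts on $C'$ to $Z'_{\eta'}([0])$. At the point $\jmath(z,w)$ the fibre of $\cF'$ is $\cF_z$, and the image of $(x,\lambda)$ in $\cF_z^g$ is that of $x+w\lambda$. Therefore $\jmath^*\cF'=\pr^*\cF$. Moreover, over $C\times A$,
\[
\jmath^*\cZ'_{\eta'}(T,(\mu,\mu'))=\coprod_\lambda\cZ_\eta(T-h(\lambda),\mu)\times A,\qquad u'=u+u_\lambda .
\]
These identifications are algebraic: the first because $A$ is projective, and the second because both sides are smooth and finite over $C\times A$. The excess bundles are the same as in Lemma \ref{l:functorial}(2).

Finally, the pullback of $[0]$ to $E_J^g\times A$ under $(y,w)\mapsto y+u_\lambda w$ is the graph of $-u_\lambda$. So $\pr_*((u+u_\lambda)^*[0]\cdot\xi)=u^*(-u_\lambda)_*\xi$. The sign is irrelevant, because $\xi$ is symmetric.
\end{proof}

From now on assume that $\rk\Lambda\ge2pq^3$, and put $K=2pq$. Let $N=\sum N_{cd}e_ce_d^\dagger$ be a variable element of $\fu_{J,\C}$. Let $\fm$ denote the ideal of polynomials on $\fu_{J,\C}$ that vanish at the origin.

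\begin{lemma}\label{l:eigen}
There is a polynomial map $\Upsilon:\fu_{J,\C}\to\cD(A)$ with $\Upsilon(0)=[0]$ and
\[
\Omega_{cd}\cap\Upsilon(N)\equiv N_{cd}\,\Upsilon(N)\pmod{\fm^{K+1}}\qquad\text{for all }c,d .
\]
As a family of polyvectors, it depends only on $J_\R$, $\Lambda_\R$, $K$ and the chosen bases.
\end{lemma}

\begin{proof}
Since $r\le q$, we can choose $r^2$ disjoint sets $I_{cd}$, each consisting of $K$ indices $l$. For $l\in I_{cd}$ put $y_l=\partial/\partial w_{cl}\wedge\partial/\partial\bar w_{dl}$. Let $\mathsf e_{cd,j}$ be the $j$th elementary symmetric function of the $y_l$ with $l\in I_{cd}$. Define
\[
\Upsilon(N)=\prod_{c,d}\ \sum_{j=0}^K\frac{(K-j)!}{K!}\,N_{cd}^{\,j}\,\mathsf e_{cd,j}.
\]
On products of the $y_l$, contraction with $\Omega_{cd}$ acts as $\sum_{l\in I_{cd}}\partial/\partial y_l$. It therefore sends $\mathsf e_{cd,j}$ to $(K-j+1)\mathsf e_{cd,j-1}$, and it does not affect the other factors. This gives the congruence modulo $N_{cd}^{K+1}$.
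\end{proof}

Let $t$ be another variable element of $\fu_{J,\C}$. Define
\[
\Psi_t:\sA(C')\to\sA(C)[t],\qquad \Psi_t(\beta)=\pr_*\big(\jmath^*\beta\cdot\Upsilon(\Theta-t)\big).
\]
Let $\chi$ be a linear form on $\fu_{J,\C}$. By Lemmas \ref{l:product}(1) and \ref{l:eigen}, multiplication by $\chi(\jmath^*\Theta')$ acts on $\Upsilon(\Theta-t)$ as multiplication by $\chi(\Theta)-\chi(\Theta-t)=\chi(t)$. The error consists of terms of degree greater than $K$ in $\Theta-t$. Monomials in $\Theta$ of degree greater than $\dim C=pq-r^2$ vanish. We obtain
\begin{equation}\label{e:Psi}
\Psi_t\big(\chi(\Theta')\beta\big)\equiv\chi(t)\,\Psi_t(\beta)\pmod{\fm^{pq+1}},\qquad \Psi_t(\beta)\big|_{t=\Theta}=f^*\beta .
\end{equation}

\subsection{The splitting lemma}

The Euler class of the normal bundle of a stratum may be a zero divisor. The next lemma shows that its annihilator dies after restriction.

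\begin{lemma}\label{l:annihilator}
Keep the notation above. Let $\chi_1,\dots,\chi_{r^2}$ be a basis of $\fu_{J,\C}^\vee$, and put $b_i'=\chi_i(\Theta')$ and $b_i=\chi_i(\Theta)$. If $\beta\in\sA(C')$ satisfies $b_1'\cdots b_s'\,\beta\in(b_{s+1}',\dots,b_{r^2}')$, then $f^*\beta\in(b_{s+1},\dots,b_{r^2})$.
\end{lemma}

\begin{proof}
Put $t_i=\chi_i(t)$. By \eqref{e:Psi}, $t_1\cdots t_s\Psi_t(\beta)$ lies in $(t_{s+1},\dots,t_{r^2})+\fm^{pq+1}$. Comparing coefficients shows that $\Psi_t(\beta)$ lies in $(t_{s+1},\dots,t_{r^2})+\fm^{pq+1-s}$. Now substitute $t=\Theta$, and use $pq+1-s>\dim C$.
\end{proof}

\begin{proposition}[Splitting lemma]\label{p:splitting}
Given $L$, there is a positive definite lattice $\Lambda_0$ with the following property. For each $\Lambda=a\Lambda_0$ there is a morphism of good pairs $f:X^\Sigma\to X'^{\Sigma'}$, with $L'=L\oplus\Lambda$, such that $f^*\alpha=0$ for every $\alpha\in\sA(X'^{\Sigma'})$ that vanishes on $B'^\circ_\eta$ for all full cones $\eta$.
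\end{proposition}

\begin{proof}
Put $L_0=L$ and $L_i=L_{i-1}\oplus\Lambda_i$ for $1\le i\le q^2$. Here $\Lambda_i$ is positive definite of rank at least $2p_{i-1}q^3$, where $(p_{i-1},q)$ is the signature of $L_{i-1}$. Let $\Lambda_0=\bigoplus_{i\geq1}\Lambda_i$. Only the ranks matter below, so we may assume $a=1$.

Choose a good pair $(\Gamma',\Sigma')$ for $L'=L_{q^2}$. Put $V_i=L_{i,\Q}$ and $\Gamma_i=\Gamma'\cap\mathrm U(V_i)$. Let $\Sigma_i$ consist of the cones $\sigma\in\Sigma'$ with $J_\sigma\subset V_i$. For $J\subset V_i$, the lattice $\fu_{J,\Z}$ is the same for $\Gamma_i$ as for $\Gamma'$. So $\Sigma_i$ is a smooth admissible fan, and no two rays of one cone are equivalent. By (T1), the resulting compactifications form a chain of immersions
\[
\overline X_0\to\overline X_1\to\dots\to\overline X_{q^2}=X'^{\Sigma'},
\]
each of them transverse to the strata. In particular these maps are finite, so each $\overline X_i$ is projective and each pair is good.

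Let $\alpha_i$ be the pullback of $\alpha$ to $\overline X_i$. By (T2), $\alpha$ vanishes on every open stratum. Hence so does each $\alpha_i$. Let $\overline X_i^{\le s}$ be the union of the open strata of codimension at most $s$. We show by induction on $s$ that $\alpha_{q^2-s}$ vanishes on $\overline X_{q^2-s}^{\le s}$. This is clear for $s=0$. The case $s=q^2$ is the proposition, because cones have dimension at most $q^2$.

Suppose that $\alpha_i$ vanishes on $\overline X_i^{\le s-1}$. By \eqref{e:loc}, on $\overline X_i^{\le s}$ we can write
\[\alpha_i=\sum_{\dim\sigma=s}\iota_{\sigma*}\beta_\sigma,\qquad\beta_\sigma\in\sA(B_\sigma^\circ).\]
Restricting to $B_\sigma^\circ$ gives $b_1\cdots b_s\,\beta_\sigma=0$. By \eqref{e:stratum} and Lemma \ref{l:annihilator}, $\beta_\sigma$ pulls back to zero on every stratum of $\overline X_{i-1}$ that lies over $B_\sigma^\circ$. By transversality, $\alpha_{i-1}$ vanishes on $\overline X_{i-1}^{\le s}$.
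\end{proof}

\subsection{Modularity on the strata}

\begin{proposition}\label{p:strata}
Assume \eqref{M}. For every $L$ of signature $(p,q)$, every good pair and every full cone $\eta$, the series $\widehat\Phi_L|_{B_\eta^\circ}$ is modular of weight $m$ and type $\rho_L$.
\end{proposition}

\begin{proof}
Put $J=J_\eta$ and $C=B_\eta^\circ$. Fix a positive definite lattice $\Lambda_0$ of rank $n\ge2pq^3$, large enough for \eqref{M} to apply in signature $(p+n,q)$. For $\lambda\in\Lambda_{0,\R}^g$ put
\[
\omega(\lambda)=u_{\lambda*}\Upsilon(N)\in\big(\C[N]/\fm^{K+1}\big)\otimes\cD(E_J^g).
\]
This is a polynomial in $\lambda$ and $\lambda^\dagger$. Let $\cW$ be the span of its values. It contains $\omega(0)=[0]$.

\smallskip\noindent\emph{Step 1: two identities for $\omega$.}
Let $\phi$ be an invariant form on $E_J^g$. The coordinate of $w\lambda$ along $e_c^{(i)}$ is $\sum_lw_{cl}\lambda_{li}$. Hence
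\[
\frac{\partial}{\partial\lambda_{li}}u_\lambda^*\phi=\sum_cdw_{cl}\wedge u_\lambda^*\big(e_c^{(i)}\lrcorner\,\phi\big),
\]
and similarly for $\partial/\partial\bar\lambda_{lj}$. By \eqref{e:nu} this gives
\[\Delta_Ru_\lambda^*\phi=\sum_{c,d}\Omega_{cd}\wedge u_\lambda^*\big(\nu(e_ce_d^\dagger,R)\lrcorner\,\phi\big).\]
Evaluate both sides on $\Upsilon(N)$ and use Lemma \ref{l:eigen}. We get
\begin{equation}\label{e:laplace}
\Delta_R\,\omega=\nu(N,R)*\omega .
\end{equation}
In particular $\cW$ is stable under multiplication by $\nu(N,R)$. For every $\Lambda=a\Lambda_0$ we have
\begin{equation}\label{e:hat}
\theta_{\Lambda,\omega}=e^{\nu(N,R)}*\widehat\theta_{\Lambda,\omega}.
\end{equation}

Next, let $\mathsf t_\tau$ be the automorphism of $\bigwedge^*(J_\R^g\oplus\overline{J_\R^g})$ induced by $y\mapsto y\tau$ on the first summand and by the conjugate of $y\mapsto y\tau^*$ on the second. Then $\omega^\tau=\mathsf t_\tau\omega$. So $\mathsf t_\tau$ preserves $\cW$. It also fixes $[0]$.

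\smallskip\noindent\emph{Step 2: input from the interior.}
For $\xi\in\cW$ define a formal series with coefficients in $\sA(C)$ by
\[
F(\xi)=\sum_{T,\mu}Z_\eta(T,\mu;\xi)\big|_{N=\Theta}\ \bq^T\fe_\mu .
\]
The substitution makes sense because $K\ge\dim C$. We claim that, for each $\Lambda=a\Lambda_0$, the series $F(\theta_{\Lambda,\omega})$ is a holomorphic modular form of weight $m+n$ and type $\rho_L\otimes\rho_\Lambda$.

By (T4), after passing to a good pair that maps to the given one, we have a morphism to a good pair for $L'=L\oplus\Lambda$. This replaces $C$ by a finite cover. By Lemma \ref{l:functorial}(2), it replaces $F$ by its pullback. Pullback along a finite cover is injective, so this step is harmless. Lemma \ref{l:product}(2) now gives
\[
F(\theta_{\Lambda,\omega})=\Psi_0\big(\overline\Phi_{L'}|_{C'}\big).
\]

By \eqref{e:loc}, a class on $X'^{\Sigma'}$ that vanishes on $X'$ is a sum of pushforwards from boundary divisors. Each of these divisors either contains $C'$ or is disjoint from it. So the restriction of such a class to $C'$ lies in the ideal generated by the components of $\Theta'$. By \eqref{e:Psi}, $\Psi_0$ kills this ideal. Thus $F(\theta_{\Lambda,\omega})$ is the image of the interior series $\Phi_{L'}$ under a linear map, and the claim follows from \eqref{M}.

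\smallskip\noindent\emph{Step 3: removing the theta series.}
Apply a linear form on $\sA(C)$. By Lemma \ref{l:division}(2), $F$ is convergent. For $\xi\in\cW$ put
\[G_\tau(\xi)=F\big(e^{\nu(N,R(\tau))}*\xi\big)(\tau).\]
By \eqref{e:hat}, $G_\tau(\widehat\theta_{\Lambda,\omega}(\tau))=F(\theta_{\Lambda,\omega})(\tau)$. Compare the transformation law of Step 2 under $\sS$ with Lemma \ref{l:theta}, and cancel the factor $\det(\tau)^n\rho_\Lambda(\sS)$. We obtain
\[
G_{-\tau^{-1}}(\mathsf t_\tau\xi)=\det(\tau)^m\rho_L(\sS)\,G_\tau(\xi)
\]
for every component $\xi$ of $\widehat\theta_{\Lambda,\omega}(\tau)$. By Lemma \ref{l:division}(1), this identity holds for all $\xi\in\cW$.

Take $\xi=[0]$. By Proposition \ref{p:completed}(1), $G_\tau([0])=\widehat\Phi_L|_C$. So this series is convergent and satisfies the law for $\sS$. The other generators are covered by Proposition \ref{p:completed}(3).
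\end{proof}

\section{Proofs of the main theorems}\label{s:proofs}

\subsection{The completion}

We assume \eqref{M} and prove that $\widehat\Phi_L$ is modular with values in $\sA^{gq}(X^\Sigma)$.

Take $\Lambda=a\Lambda_0$ and $f$ as in Proposition \ref{p:splitting}. Then $f^*$ factors through the restriction map to $\bigoplus_\eta\sA(B'^\circ_\eta)$, where $\eta$ runs over the finitely many orbits of full cones. By Proposition \ref{p:strata}, applied to $L'$, the series $f^*\widehat\Phi_{L'}$ is modular. By Proposition \ref{p:completed}(2), this series equals $\widehat\Phi_L\otimes\theta_\Lambda$.

This conclusion holds for one good pair for $L$. It then holds for every good pair. Indeed, any two are dominated by a third, and $\widehat\Phi_L$ is compatible with pullback by Proposition \ref{p:completed}(2). Pullback along a generically finite surjection of smooth projective varieties is injective.

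Apply a linear form, and use Lemma \ref{l:division}(2) with $\omega=1$ for the coefficient of each monomial in $R$. This shows that $\widehat\Phi_L$ is convergent. The form $\theta_\Lambda$ is modular and is nonzero on a dense set. So we may cancel it from the transformation law of $\widehat\Phi_L\otimes\theta_\Lambda$. Hence $\widehat\Phi_L$ is modular.

Hypothesis \eqref{M} holds in cohomology by Theorem \ref{t:input}(1). This proves Theorem \ref{t:completion}.\qed

\subsection{The corrections}

We continue to assume \eqref{M}. In the rational cohomology or Chow group of $X^\Sigma$, let $\mathcal B$ be the span of the algebraic cycles supported in the boundary. Choose a linear projector $\varpi$ with kernel $\mathcal B$, and put $\widetilde Z(T,\mu)=\varpi\overline Z(T,\mu)$. Then $\widetilde Z(T,\mu)-\overline Z(T,\mu)\in\mathcal B$. By \eqref{e:main}, $\varpi\overline\Phi_L=\varpi\widehat\Phi_L$. The left side does not involve $R$, and the right side is modular. This proves Theorem \ref{t:existence}.

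Suppose that $2g\le m-r_0$. By Propositions \ref{p:completed}(4) and \ref{p:projection}, the series $\Pi_m\widehat\Phi_L$ is a holomorphic modular form. Its coefficients are the classes in Theorem \ref{t:explicit}. The empty partition contributes $\overline Z(T,\mu)$, and the other partitions contribute boundary cycles. These cycles have rational coefficients, because $\nu$ and the decomposition $\bigoplus\cP_\varkappa$ are defined over $\Q$ for the rational structure $\Herm_g(k)$. This proves Theorem \ref{t:explicit}.

All of these arguments apply to both choices of $\sA$. Together with Theorem \ref{t:input}(2), they prove Theorem \ref{t:chow}.\qed

\subsection{Ball quotients}

We now prove Theorem \ref{t:ball}. Let $(p,q)=(n+1,1)$. The nonzero cones are the rays $\R_{\ge0}N_J$, indexed by the isotropic lines $J$. The boundary $B$ is the disjoint union of the varieties $B_J=C_J$.

Choose an isotropic line $J'$ that is not orthogonal to $J$, and put $M=(J\oplus J')^\perp$. The map $w\mapsto J'_\R\oplus(1-w)M_\R$ identifies $B_J$ with a quotient of $\Hom_\C(M_\R,J_\R)$ by a lattice. The computation \eqref{e:cocycle} applies with $M$ in place of $\Lambda_\Q$. It shows that $D\in\cD(B_J)$.

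The variety $\cZ_J(T,\mu)$ is a disjoint union of copies of $B_J$. They are indexed by the $x\in(\mu+L^g)\cap(J^\perp)^g$ with $h(x)=T$, taken modulo $(L\cap J)^g$. On the copy indexed by $x$, the map $u$ is $u_x:w\mapsto wx$ followed by a torsion translation; here we project $x$ to $M^g$. Torsion translations act trivially on rational Chow groups. Hence
\[
Z_J(T,\mu;\xi)=\sum_xu_x^*\xi\in\cD(B_J)\qquad(\xi\in\cD(E_J^g)).
\]
Put $z(x)=u_x^*[0]=z(x_1)\cdots z(x_g)$. The coordinates of $z(x)$ are, up to constants, the products of a maximal minor of $x$ with the conjugate of another. So they span the space $\cF_{n,g}$ of polynomials used in \cite{GT}. It follows that the correction of \cite[Theorem 1.4]{GT} has the form $\psi(\overline Z(T,\mu)|_B)$ with $\psi$ linear, however its polynomials are normalized.

\begin{proof}[Proof of Theorem \ref{t:ball}(1)]
By \eqref{e:main}, we have $\widehat\Phi_L=\overline\Phi_L+\iota_*\Xi$, where $\Xi$ has coefficients in $\cD^{g-1}(B)$. Hence $\widehat\Phi_L|_B=\overline\Phi_L|_B-D\,\Xi$.

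Since $2(g-1)<n$, hard Lefschetz shows that $D:\cD^{g-1}(B)\to\cD^g(B)$ is injective. Let $\varrho$ be the left inverse that kills the primitive classes. Then
\[
\overline\Phi_L+\iota_*\varrho\big(\overline\Phi_L|_B\big)=\widehat\Phi_L+\iota_*\varrho\big(\widehat\Phi_L|_B\big).
\]
The left side is the corrected series, and it does not involve $R$. The right side is modular in the Chow group by Theorem \ref{t:chow}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ball}(2)]
We work in cohomology and let the genus $j$ vary. Let $\cS^j\subset H^{2j}(B,\R)$ be the real span of the classes $\overline Z(T,\mu)|_B$ of genus $j$, and put $\cS^0=\R\cdot1$.

In genus one, $\nu(N_J,1)=c_J[E_J]$ with $c_J>0$. Let $c$ be the locally constant function on $B$ with these values. If $(\varepsilon_l)$ is an orthonormal basis of $M_\R$, then \eqref{e:nu} and the formula for $\Theta_A$ give $cD=\sum_lz(\varepsilon_l)$ on $B_J$. Let $\sL$ be multiplication by this K\"ahler class, and let $\sL^*$ be the dual Lefschetz operator.

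Put $\zeta(T,\mu;R)=\sum_JZ_J(T,\mu;\nu(N_J,R))$. The part of $\widehat Z$ that is linear in $R$ is $\iota_*\zeta$, and its restriction to $B$ is $-D\zeta$. We need two special values:
\begin{align}
\zeta\big(T\oplus0,(\mu,0);\operatorname{diag}(0,\dots,0,1)\big)&=c\,\overline Z(T,\mu)|_B,\label{e:zeta1}\\
\zeta(T,\mu;T)&=c\,\sL^*\big(\overline Z(T,\mu)|_B\big)\qquad(T>0).\label{e:zeta2}
\end{align}
The first holds because the last vector $x_j$ must be zero in $M$. For the second, we check that $u_x^*\nu(N_J,h(x))=c\,\sL^*z(x)$ for linearly independent $x$. Both sides are multiplied by $|\det U|^2$ under $x\mapsto xU$. For orthonormal $x$, both equal $c\sum_i\prod_{i'\ne i}z(x_{i'})$.

\smallskip\noindent\emph{Stability of the spaces $\cS^j$.}
A linear form that kills $\cS^j$ kills $\overline\Phi_L|_B$. By Theorem \ref{t:completion} and Lemma \ref{l:unique}, it also kills $\widehat\Phi_L|_B$. Therefore $D\zeta(T,\mu;R)\in\cS^j$ for all Hermitian $R$.

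By \eqref{e:zeta1}, we get $\sL\cS^{j-1}\subset\cS^j$. Since $\overline Z(T,\mu)|_B=0$ for singular $T$, equation \eqref{e:zeta2} gives $\sL\sL^*\cS^j\subset\cS^j$. The operator $\sL\sL^*$ is diagonalizable, and its kernel is the primitive cohomology. So $\cS^j$ contains the primitive parts of its elements.

\smallskip\noindent\emph{A nonzero primitive class.}
Put $\ell=n+1-g$, so that $0\le2\ell\le n$. We claim that $\cS^\ell$ contains a primitive class $\alpha\ne0$. If $\ell=0$, take $\alpha=1$.

If $\ell>0$, choose $J$ and a tuple $x\in(L\cap J^\perp)^\ell$ that is linearly independent modulo $J$. Replace $L$ by $aL$. For large $a$, the image of $x+aL^\ell\cap (J^\perp)^\ell$ in $M^\ell$ contains no other tuple with Gram matrix $h(x)$. So $\overline Z(h(x),x)|_{B_J}=z(x)$. For a suitable orthonormal basis, this is a positive multiple of $z(\varepsilon_1)\cdots z(\varepsilon_\ell)$. In the Hodge metric it is not orthogonal to the primitive class $\prod_{i\le\ell}(z(\varepsilon_i)-z(\varepsilon_{\ell+i}))$. Its primitive part is therefore nonzero, which proves the claim.

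\smallskip\noindent\emph{Conclusion.}
Suppose that $\overline\Phi_L+\psi(\overline\Phi_L|_B)$ is modular in genus $g$. By Lemma \ref{l:unique}, it equals $\widehat\Phi_L+\psi(\widehat\Phi_L|_B)$. The terms linear in $R$ give $\iota_*\zeta=\psi(D\zeta)$. By \eqref{e:zeta1}, it follows that
\[\iota_*(c\beta)=\psi(\sL\beta)\qquad\text{for all }\beta\in\cS^{g-1}.\]

Take $\beta=\sL^{n-2\ell}\alpha$. It lies in $\cS^{n-\ell}=\cS^{g-1}$ and satisfies $\sL\beta=0$. Hence $\iota_*(c\beta)=0$. On the other hand, by the definition of $\cS^\ell$, the class $\alpha$ is the restriction of a class $\widetilde\alpha$ on $X^\Sigma$. The Hodge--Riemann relations give
\[
(-1)^\ell\int_{X^\Sigma}\widetilde\alpha\cdot\iota_*(c\beta)=(-1)^\ell\int_Bc\,\alpha\cdot\sL^{n-2\ell}\alpha>0 .
\]
This is a contradiction.
\end{proof}

\end{document}
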